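\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\sM}{\mathsf M}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Landau--Coulomb equation with spatial viscosity]{Global regularity for the inhomogeneous Landau--Coulomb equation\\ with arbitrarily small spatial viscosity}
\author{Claude}
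\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with Coulomb interactions in dimension three, possibly coupled with a Poisson field of either sign, after adding a viscous term $\kappa\Delta_xf$. The collision operator is left unchanged. For every $\kappa>0$ and every non-negative Schwartz datum, we prove that there is a unique global smooth solution. When there is no field, this solution converges to the Maxwellian equilibrium. The proof gives unconditional bounds on the hydrodynamic densities and a bound on the Fisher information at each point of space. The case $\kappa=0$ remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Landau--Coulomb equation with spatial viscosity}

We consider the equation
\begin{equation}\label{eq:main}
(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)f=\kappa\Delta_xf+Q(f,f)\quad\text{in }(0,\infty)\times\T^3\times\R^3,
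\end{equation}
where $f\ge0$, $\kappa>0$ and $\T^3=\R^3/\mathbb Z^3$. The collision operator is Landau's original one. It acts at each fixed $(t,x)$ by
\begin{equation}\label{eq:Q}
Q(g,f)=\nabla_v\cdot\int_{\R^3}a(v-w)\big[g(w)\nabla f(v)-f(v)\nabla g(w)\big]\dd w,\qquad a(z)=\frac{\Pi(z)}{|z|},
\end{equation}
with $\Pi(z)$ the orthogonal projection onto $z^\perp$. The field is
\[
E=E[f]=\sigma\nabla_x\Delta_x^{-1}\Big(\rho-\int_{\T^3}\rho\dd x\Big),\qquad\rho=\int_{\R^3}f\dd v,\qquad\sigma\in\R .
\]
For $\kappa=0$, this is the Landau equation if $\sigma=0$. Otherwise it is the Vlasov--Poisson--Landau system of a plasma ($\sigma>0$) or of a gravitating gas ($\sigma<0$). We write $\cS$ for the smooth functions on $\T^3\times\R^3$ that decay, with all their derivatives, faster than any power of $|v|$.

\begin{theorem}[Global well-posedness]\label{thm:main}
Let $\kappa>0$, $\sigma\in\R$ and $0\le f_{in}\in\cS$. Then \eqref{eq:main} has a unique non-negative solution $f\in C^1([0,\infty);\cS)$ with $f(0)=f_{in}$.
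\end{theorem}

The datum can be arbitrarily large and can contain vacuum, and $\kappa$ can be arbitrarily small. Our second result describes the long-time behaviour.

\begin{theorem}[Convergence to equilibrium]\label{thm:relax}
In Theorem~\ref{thm:main}, assume that $\sigma=0$ and $f_{in}\not\equiv0$. Let $\mu=\mu(v)$ be the Maxwellian with the same total mass, momentum and energy as $f_{in}$. Then, as $t\to\infty$,
\[
\iint f(t)\log\frac{f(t)}{\mu}\dd x\dd v\to0\qquad\text{and}\qquad\iint(1+|v|^2)|f(t)-\mu|\dd x\dd v\to0 .
\]
\end{theorem}

\begin{remark}
Our bounds degenerate as $\kappa\to0$. They do not settle the regularity problem for the inviscid equation.
\end{remark}

\subsection{Large solutions of the Landau equation and of its models}

For $\kappa=0$, global smooth solutions are known in perturbative regimes, such as near a Maxwellian \cite{guo02,guo12}. For general large data, only renormalized solutions with a defect measure are known to exist globally \cite{villani}. The regularity programme surveyed in \cite{silvestre} splits the problem in two. One has first to bound the hydrodynamic densities, and then to deduce smoothness from these bounds. The first step is open for physical potentials. For the very hard potentials $a(z)=|z|^{\gamma+2}\Pi(z)$ with $\gamma\in(\sqrt3,2]$, it fails because of implosions \cite{bcg}. The second step has been carried out for moderately soft potentials \cite{gimv,css,hs}. In the Coulomb case it is open as well, and the known continuation criteria assume more than hydrodynamic bounds \cite{hst20,ghs}.

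For solutions that do not depend on $x$, Guillen and Silvestre \cite{gs} proved that the Fisher information decreases, and deduced global regularity. Their theorem is an essential input of our proof.

Unconditional results for inhomogeneous equations have so far been obtained by changing the collision operator. Imbert and Mouhot \cite{im} replaced it with $\rho\nabla_v\cdot(\nabla_vf+vf)$; see also \cite{az}. This toy operator has a maximum principle and conserves neither momentum nor energy. Gualdani, Guillen, Pavlovi\'c, Taskovi\'c and Zamponi \cite{fuzzy} delocalized the collisions in $x$. They used Fisher information to treat a range of soft potentials that does not reach the Coulomb case. Golding and Henderson \cite{gh} treated the Coulomb potential for fermions, where the exclusion principle bounds $f$ a priori.

To our knowledge, Theorem~\ref{thm:main} is the first global regularity result for arbitrary inhomogeneous data in which the operator \eqref{eq:Q} is kept as it is. For \eqref{eq:main}, it completes both steps of the programme. Theorem~\ref{thm:relax} does not assume the uniform regularity bounds required in \cite{dv}.

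\subsection{Motivation and background for the viscous term}

The term $\kappa\Delta_xf$ describes an independent Brownian perturbation of the position of each particle. Kinetic equations with such a spatial diffusion were proposed by Klimontovich \cite{klimontovich} for gases and plasmas, and by Abramov \cite{abramov} for the Boltzmann equation. It is also the kinetic counterpart of the usual viscous approximation of conservation laws. When $\sigma=0$, it respects Galilean invariance, the $H$-theorem, and the local conservation of mass, momentum and energy. Thus \eqref{eq:main} contains the fluid motion that the toy model of \cite{im} was designed to remove.

The viscosity does not make the usual global quantities subcritical. Without the transport and field terms, \eqref{eq:main} is invariant under $f\mapsto\lambda^2f(\lambda^2t,\lambda x,\ell v)$. This multiplies the mass by $\lambda^{-1}\ell^{-3}$ and the total Fisher information $\iint|\nabla_vf|^2/f$ by $\lambda^{-1}\ell^{-1}$. Neither quantity detects a concentration with $\lambda,\ell\gg1$. We therefore need to bound the Fisher information at each point $x$, although it is transported with unbounded velocities.

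\subsection{Strategy of proof for global well-posedness}

There are five steps.
\begin{enumerate}
\item The local Fisher information $i(t,x)=\int|\nabla_vf|^2/f\dd v$ satisfies
\begin{equation}\label{eq:intro-fisher}
(\partial_t-\kappa\Delta_x)i+\nabla_x\cdot\int v\frac{|\nabla_vf|^2}f\dd v\le\frac3{2\kappa}\rho .
\end{equation}
The collisions have a good sign by \cite{gs}. The viscosity has a good sign by convexity, as for reaction--diffusion systems with equal diffusivities \cite{ccs}, and it absorbs the commutator with the transport.
\item The local conservation laws bound $\sup\rho$ by the power $7/12$ of the fourth moment $M_4$. With the first step, this controls the diffusion coefficients in $L^2_x$. A duality argument then gives $\sup M_4\lesssim1+\sup M_4^{7/8}$, and all hydrodynamic upper bounds follow.
\item A logarithmic estimate in the manner of Nash \cite{nash} shows that the collision operator stays elliptic.
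\item A Moser iteration gives $\sup f\lesssim1+(\sup i)^{12}$, while \eqref{eq:intro-fisher} gives $\sup i\lesssim1+(\sup f)^{1/24}$. Hence $f$ is bounded.
\item H\"older and Schauder estimates control the norm that determines the lifespan of local solutions. This last step follows the scheme of \cite{im,hs}.
\end{enumerate}

\subsection{Perspectives}

The main question is the limit $\kappa\to0$. An intermediate one is how far $-\Delta_x$ can be weakened to a fractional power. It would also be natural to seek smoothness bounds that are uniform in time, and a rate in Theorem~\ref{thm:relax}. We obtain neither here.

\subsection{Organisation of the article}

Section~\ref{sec:laws} derives the balance laws, including \eqref{eq:intro-fisher}. Section~\ref{sec:hydro} contains the hydrodynamic bounds and the ellipticity. Theorems~\ref{thm:main} and~\ref{thm:relax} are proved in Sections~\ref{sec:global} and~\ref{sec:relax}.

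\subsection{Notation}

\subsubsection{Solutions}
We set $\vv=(1+|v|^2)^{1/2}$ and $\|f\|_{n,k}=\sum_{|\alpha|\le n}\sup\vv^k|\partial^\alpha_{x,v}f|$. A \emph{smooth solution} is a non-negative solution of \eqref{eq:main} of class $C^1$ in time with values in $\cS$. If $0\le f\in\cS$ and $y=(x,v)$, Taylor's formula gives
\[
|\nabla f(y)|^2\le Cf(y)\sup_{|y'-y|\le1}(f+|\nabla^2f|)(y').
\]
Hence $|\nabla_{x,v}f|^2/f$, set to zero where $f=0$, is bounded and rapidly decreasing.

\subsubsection{Densities and total quantities}
We use
\begin{gather*}
m_k=\int\vv^kf\dd v,\qquad j=\int vf\dd v,\qquad i_k=\int\vv^k\frac{|\nabla_vf|^2}f\dd v,\qquad h=\sup_{v}\int\frac{f(w)}{|v-w|}\dd w,\\
M_k=\int m_k\dd x,\qquad I=\int i_0\dd x,\qquad X=\iint\frac{|\nabla_xf|^2}f\dd x\dd v,\qquad H=\iint f\log f\dd x\dd v .
\end{gather*}
Thus $\rho=m_0$ and $i=i_0$. For a function $g$ of $v$ alone we write $\rho[g]$, $i[g]$ and $h[g]$. In integrals over $(v,w)$, we set $z=v-w$, and a star means evaluation at $w$.

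\subsubsection{The heat kernel}
The norm of $L^p(\T^3)$ is $\|\cdot\|_p$. The kernel $G_\tau$ of $e^{\kappa\tau\Delta_x}$ on $\T^3$ satisfies, for $\tau$ in any bounded interval,
\begin{equation}\label{eq:heat}
\|\nabla^nG_\tau\|_p\le C\tau^{-\frac n2-\frac32(1-\frac1p)} .
\end{equation}
In particular, the norm of the convolution by $\nabla G_\tau$ from $L^q$ to $L^p$ is integrable near $\tau=0$ when $0\le\frac1q-\frac1p<\frac13$.

\section{Balance laws}\label{sec:laws}

\subsection{The collision operator}

Set $A[g]=a*g$, and $A=A[f]$. Since $\nabla\cdot a=-2z/|z|^3$ and $\nabla\cdot\nabla\cdot a=-8\pi\delta_0$, we have
\begin{equation}\label{eq:nondiv}
Q(g,f)=A[g]:\nabla_v^2f+8\pi gf .
\end{equation}
For a test function $\psi(v)$, the usual symmetrization gives
\begin{align}
\int Q(g,g)\psi\dd v&=-\frac12\iint gg_*\,a(z)(\nabla\log g-\nabla\log g_*)\cdot(\nabla\psi-\nabla\psi_*)\label{eq:weak1}\\
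&=\iint gg_*\Big[a(z):\nabla^2\psi-\frac{2z}{|z|^3}\cdot(\nabla\psi-\nabla\psi_*)\Big].\label{eq:weak2}
\end{align}
This vanishes for $\psi=1,v,|v|^2$. Hence $M_0$ is constant and
\begin{equation}\label{eq:cons}
(\partial_t-\kappa\Delta_x)\rho=-\nabla_x\cdot j,\qquad(\partial_t-\kappa\Delta_x)m_2=-\nabla_x\cdot\int v\vv^2f\dd v+2E\cdot j .
\end{equation}

Define the symmetric matrix $\sM(v)$ by $\sM(v)\xi\cdot\xi=\vv^{-3}(|\xi|^2+|v\wedge\xi|^2)$. Its eigenvalues are $\vv^{-3}$ and $\vv^{-1}$. The following bounds are standard.

\begin{lemma}[Bounds on the coefficients]\label{l:coef}
Let $g\ge0$ be a Schwartz function on $\R^3$.
\begin{enumerate}
\item We have $A[g]\le h[g]\,\mathrm{Id}$ and $h[g]^2\le\rho[g]\,i[g]$.
\item If $|\nabla^2\psi|\le\Psi$, where $\Psi$ is convex with polynomial growth, then $|\int Q(g,g)\psi|\le Ch[g]\int g\Psi$.
\item If $g\ge\eps$ on a set $\mathcal O\subset B_1$ with $|\mathcal O|\ge|B_1|/2$, then $A[g]\ge c\eps\sM$.
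\item If $g\le K\vv^{-6}$, then $A[g]\le CK\sM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from the Cauchy--Schwarz inequality and Hardy's inequality $\int g_*|z|^{-2}\dd w\le4\int|\nabla\sqrt g|^2$. For (2), insert $|\nabla\psi-\nabla\psi_*|\le|z|(\Psi+\Psi_*)$ in \eqref{eq:weak2}.

For the last two items, write $A[g]\xi\cdot\xi=\int g_*|z\wedge\xi|^2|z|^{-3}\dd w$. Every affine function $\ell$ satisfies $\int_{\mathcal O}|\ell|^2\ge c\int_{B_1}|\ell|^2$, and $\int_{B_1}|z\wedge\xi|^2\dd w\ge c(|\xi|^2+|v\wedge\xi|^2)$. This gives (3). In (4), on the region $|z|\ge\vv/4$ the integrand is at most $Cg_*\langle w\rangle^2\sM\xi\cdot\xi$. On its complement we have $g_*\le CK\vv^{-6}$, and the contribution is at most $CK\vv^{-4}|\xi|^2$.
\end{proof}

\subsection{Renormalization and entropy}

In the rest of this section, $f$ is a positive smooth solution on $[0,T]$. Multiply \eqref{eq:main} by $\psi(v)\beta'(f)$, use \eqref{eq:nondiv} and integrate by parts in $v$. This gives
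\begin{multline}\label{eq:renorm}
(\partial_t-\kappa\Delta_x)\int\psi\beta(f)\dd v+\int\psi\,v\cdot\nabla_x\beta(f)\dd v+\int\psi\beta''(f)\big(\kappa|\nabla_xf|^2+A\nabla_vf\cdot\nabla_vf\big)\dd v\\
=\int\Big[\beta(f)\big(E\cdot\nabla\psi-A:\nabla^2\psi\big)-2\beta'(f)A\nabla_vf\cdot\nabla\psi+8\pi\psi f\big(f\beta'(f)-\beta(f)\big)\Big]\dd v .
\end{multline}
After integration in $(t,x)$, this identity also holds for $\beta(f)=f\log f$ and $\psi=\vv^k$. Indeed, one can apply it to $(f+\delta)\log(f+\delta)-\delta\log\delta$ and let $\delta\to0$ by dominated convergence, thanks to the decay of $|\nabla f|^2/f$. For $\psi=1$ we obtain
\begin{equation}\label{eq:entropy}
H(t)+\int_0^t\Big(\kappa X+\int\cD[f]\dd x\Big)\dd s=H(0),
\end{equation}
where
\[
\cD[g]=\int\frac{A[g]\nabla g\cdot\nabla g}g-8\pi\int g^2=\frac12\iint\frac{gg_*}{|z|}\big|\Pi(z)(\nabla\log g-\nabla\log g_*)\big|^2\ge0 .
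\]

\subsection{The local Fisher information}

We use the following case of \cite[Theorems 1.1 and 1.2]{gs}.

\begin{theorem}[Guillen--Silvestre]\label{thm:gs}
Let $g\ge0$ be a smooth, rapidly decreasing solution of $\partial_sg=Q(g,g)$ in $[0,s_0]\times\R^3$, with $g(0)$ bounded by a Maxwellian. Then $s\mapsto i[g(s)]$ is non-increasing.
\end{theorem}

We need an infinitesimal form of this result. The first variation of $i$ at $F$ is $\Gamma[F]=-2\Delta\log F-|\nabla\log F|^2$.

\begin{lemma}\label{l:gs}
Let $F$ be smooth on $\R^3$, with $F\ge c\vv^{-8}$ for some $c>0$ and $|\partial^\alpha F|\le C_\alpha\vv^{-8}$ for all $\alpha$. Then $\int\Gamma[F]Q(F,F)\dd v\le0$.
\end{lemma}

\begin{proof}
Let $F_\eta=Fe^{-\eta|v|^2}$ with $0<\eta\le1$, and let $g$ be the homogeneous solution with $g(0)=F_\eta$. For short times it is $C^1$ with values in $\cS$, by Proposition~\ref{p:local}, whose proof does not use this lemma. Expanding $\int g|\nabla\log g-\nabla\log F_\eta|^2\ge0$ and using Theorem~\ref{thm:gs}, we get
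\[
\int g(s)\Gamma[F_\eta]\le i[g(s)]\le i[F_\eta]=\int g(0)\Gamma[F_\eta].
\]
Differentiating at $s=0$ gives $\int\Gamma[F_\eta]Q(F_\eta,F_\eta)\le0$. The integrand is bounded by $C\vv^{-6}$ uniformly in $\eta$, so we can let $\eta\to0$.
\end{proof}

\begin{proposition}[Local Fisher inequality]\label{p:fisher}
For $0\le t_0<t\le T$, we have
\begin{gather}
i(t)\le G_{t-t_0}*i(t_0)+\int_{t_0}^t\Big(|\nabla G_{t-s}|*i_1(s)+\frac3{2\kappa}G_{t-s}*\rho(s)\Big)\dd s,\label{eq:fisher-loc}\\
I(t)\le I(0)+\frac{3M_0}{2\kappa}\,t .\label{eq:fisher-glob}
\end{gather}
\end{proposition}

\begin{proof}
Let $g=\vv^{-8}$ and $F=f+\delta g$ with $0<\delta\le1$. The derivatives of $\phi=\log F$ are bounded, which justifies the computations below. With $\mathcal T=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v-\kappa\Delta_x$, we have
\[
\mathcal TF=S:=Q(F,F)+\delta R,\qquad R=E\cdot\nabla g-Q(g,f)-Q(f,g)-\delta Q(g,g).
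\]
Here $|R|\le Cg$, where $C$ depends on $f$ but not on $\delta$.

Let $\omega=|\nabla_vF|^2/F$ and $B=\nabla_x\nabla_v\phi$. Since $\mathcal T\nabla_vF=\nabla_vS-\nabla_xF$, the chain rule gives
\[
\mathcal T\omega=2\nabla_v\phi\cdot\nabla_vS-|\nabla_v\phi|^2S-2\nabla_v\phi\cdot\nabla_xF-2\kappa F|B|^2 .
\]
We integrate in $v$. The first two terms on the right give $\int\Gamma[F]S$, which is at most $\delta\int\Gamma[F]R$ by Lemma~\ref{l:gs}. The third term gives
\[
-2\int\nabla_vF\cdot\nabla_x\phi=2\int F\tr B\le2\kappa\int F|B|^2+\frac3{2\kappa}\int F .
\]
Therefore
\begin{equation}\label{eq:fisher-delta}
(\partial_t-\kappa\Delta_x)\int\omega\dd v+\nabla_x\cdot\int v\omega\dd v\le\frac3{2\kappa}\int F\dd v+C\int\frac{\delta g}F\big(|\Delta_vF|+\omega\big)\dd v .
\end{equation}
We have $|\Delta_vF|\le Cg$ and $\omega\le|\nabla_vf|^2/f+\delta|\nabla g|^2/g\le Cg$. Moreover $\delta g/F\le1$, and $\delta g/F\to0$ pointwise as $\delta\to0$. The last term in \eqref{eq:fisher-delta} thus tends to zero boundedly. Duhamel's formula followed by $\delta\to0$ gives \eqref{eq:fisher-loc}. Integrating \eqref{eq:fisher-delta} in $(t,x)$ instead gives \eqref{eq:fisher-glob}.
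\end{proof}

\section{The hydrodynamic bounds}\label{sec:hydro}

In this section and in Subsections~\ref{ss:point} and~\ref{ss:schauder}, $f$ is a positive smooth solution on $[0,T_*)$ with $T_*<\infty$, and
\begin{equation}\label{eq:lower}
f(0,x,v)\ge c_0e^{-C_0|v|^5}\quad\text{for some }c_0,C_0>0 .
\end{equation}
Lemma~\ref{l:pos} will reduce the general case to this one. We work on $[0,T]$ with $T<T_*$, where all the quantities to be estimated are finite. The constants in $\lesssim$ depend on $\kappa$, $\sigma$, $T_*$, $f(0)$ and the indices $k,n$, but never on $T$. We write
\[
[u]_p=\sup_{0\le t\le T}\|u(t)\|_p,\qquad\bar M_k=1+\sup_{0\le t\le T}M_k(t).
\]

\subsection{The energy, the field and the mass density}

\begin{lemma}\label{l:energy}
We have $\bar M_2+\int_0^T\|E\|_\infty\dd t\lesssim1$.
\end{lemma}

\begin{proof}
By Hardy's inequality on the torus,
\[
|E(x)|\lesssim\int\frac{\rho(y)}{\mathrm{dist}(x,y)^2}\dd y\lesssim\|\sqrt\rho\|_{H^1}^2\lesssim1+X .
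\]
By \eqref{eq:cons}, $\dt\sqrt{M_2}\le\sqrt{M_0}\|E\|_\infty$. Comparison with a Maxwellian gives $-H\le C+\frac32M_0\log M_2$. Using \eqref{eq:entropy}, we obtain
\[
\sqrt{M_2(t)}\lesssim1+\int_0^tX\dd s\lesssim1+\log(1+M_2(t)).
\]
This bounds $M_2$, and then $\int_0^TX$.
\end{proof}

\begin{lemma}\label{l:rho}
We have $[\rho]_\infty\lesssim\bar M_4^{7/12}$.
\end{lemma}

\begin{proof}
Let $Z=1+[m_2]_{14/5}$. Apply Duhamel's formula to the first equation in \eqref{eq:cons}. Since $\frac5{16}<\frac13$ and $|j|^2\le\rho m_2$,
\[
[\rho]_\infty\lesssim1+[j]_{16/5}\le1+[\rho]_\infty^{1/2}[m_2]_{8/5}^{1/2}.
\]
Interpolating $m_2$ between $L^1$ and $L^{14/5}$, we deduce that
\begin{equation}\label{eq:rhoZ}
[\rho]_\infty\lesssim1+[m_2]_{8/5}\lesssim Z^{7/12}.
\end{equation}
In the second equation, the flux is bounded by $(m_2m_4)^{1/2}$. Its $L^{28/19}$ norm is thus at most $(Z\bar M_4)^{1/2}$, and $\frac{19}{28}-\frac5{14}=\frac9{28}<\frac13$. Duhamel's formula, Lemma~\ref{l:energy} and \eqref{eq:rhoZ} give
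\[
Z\lesssim1+(Z\bar M_4)^{1/2}+[j]_{14/5}\int_0^T\|E\|_\infty\dd t\lesssim(Z\bar M_4)^{1/2}+Z^{19/24}.
\]
Hence $Z\lesssim\bar M_4$, and \eqref{eq:rhoZ} gives the result.
\end{proof}

\subsection{A duality estimate}

Set
\[
N=1+[h]_2,\qquad Y_k=\int_0^T\!\!\int h\,m_k\dd x\dd t .
\]
For even $k\ge4$, Lemma~\ref{l:coef}(2) gives $\dt M_k\lesssim\|E\|_\infty M_k+\int hm_{k-2}\dd x$. By Lemma~\ref{l:energy} and Gronwall's lemma,
\begin{equation}\label{eq:MY}
\bar M_k\lesssim1+Y_{k-2}.
\end{equation}
To bound $Y_k$, we show that particles cannot stay long where $h$ is large. As in the duality method for reaction--diffusion systems \cite{pierre}, we test the equation against the solution of a backward problem. The point here is that a strong damping makes the second velocity derivatives of this solution small. The collision term can then be absorbed.

\begin{lemma}[Duality estimate]\label{l:dual}
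For even $k\ge2$, we have $Y_k\lesssim N^2\bar M_k+NY_{k-2}$.
\end{lemma}

\begin{proof}
For $\lambda\ge1$, let
\[
u(t,x,v)=\int_0^{T-t}e^{-\lambda s}\big(G_s*h(t+s)\big)(x+sv)\dd s .
\]
The function $h$ is Lipschitz in $(t,x)$, as a supremum of uniformly Lipschitz functions. Hence $u$ is a classical solution of
\[
(\partial_t+v\cdot\nabla_x+\kappa\Delta_x)u=\lambda u-h,\qquad u(T)=0 .
\]
By \eqref{eq:heat} with $p=2$, for $n=0,1,2$,
\[
|\nabla_v^nu|\lesssim N\int_0^\infty e^{-\lambda s}s^{\frac n2-\frac34}\dd s\lesssim N\lambda^{-n/2}.
\]
Therefore $\psi=\vv^ku$ satisfies, uniformly in $\lambda$,
\[
|\psi|+|\nabla_v\psi|\lesssim N\vv^k,\qquad|\nabla_v^2\psi|\lesssim N\big(\lambda^{-1}\vv^k+\vv^{k-2}\big).
\]
The last bound is a convex function of $v$. Testing \eqref{eq:main} against $\psi$ gives
\[
Y_k=\iint f(0)\psi(0)+\int_0^T\!\!\iint\big(\lambda f\psi+fE\cdot\nabla_v\psi+Q(f,f)\psi\big).
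\]
By Lemmas~\ref{l:coef}(2) and~\ref{l:energy}, there is $C\ge1$ independent of $\lambda$ such that
\[
Y_k\le CN\big(\lambda\bar M_k+\lambda^{-1}Y_k+Y_{k-2}\big).
\]
We conclude by taking $\lambda=2CN$.
\end{proof}

\subsection{Upper bounds on the hydrodynamic densities}

\begin{proposition}[Hydrodynamic bounds]\label{p:hydro}
For every $k\ge0$, we have $[m_k]_\infty+[E]_\infty+[h]_2\lesssim1$.
\end{proposition}

\begin{proof}
\textbf{Step 1: total moments.} By Lemma~\ref{l:coef}(1) and \eqref{eq:fisher-glob}, $\|h\|_2^2\le\|\rho\|_\infty I\lesssim\|\rho\|_\infty$. Also $\|\rho\|_2^2\le M_0\|\rho\|_\infty$. Lemma~\ref{l:rho} thus gives
\[
N\lesssim\bar M_4^{7/24},\qquad Y_0\lesssim N[\rho]_2\lesssim\bar M_4^{7/12}.
\]
By \eqref{eq:MY} and Lemmas~\ref{l:dual} and~\ref{l:energy},
\[
\bar M_4\lesssim1+Y_2\lesssim N^2+NY_0\lesssim\bar M_4^{7/8}.
\]
Hence $\bar M_4$ is bounded. So are $N$, $Y_2$, $[\rho]_\infty$ and $[E]_\infty$. Using Lemma~\ref{l:dual} and \eqref{eq:MY} alternately, we get $\bar M_k\lesssim1$ for all $k$.

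\smallskip\noindent\textbf{Step 2: local moments.} Let $k\ge2$ be even. Lemma~\ref{l:coef}(2) and Duhamel's formula give
\[
m_k(t)\lesssim1+\int_0^t\Big(|\nabla G_\tau|*m_{k+1}(t-\tau)+G_\tau*\big((1+h)m_k\big)(t-\tau)\Big)\dd\tau .
\]
We use the elementary inequality
\begin{equation}\label{eq:split}
\vv\le\tau^{-1/4}+\tau^n\vv^{4n+1}\qquad(\tau>0,\ n\ge0).
\end{equation}
With $n=2$ it gives $m_{k+1}\le\tau^{-1/4}m_k+\tau^2m_{k+9}$. By \eqref{eq:heat}, we have $\|\nabla G_\tau\|_1\lesssim\tau^{-1/2}$, $\|\nabla G_\tau\|_\infty\lesssim\tau^{-2}$ and $\|G_\tau\|_2\lesssim\tau^{-3/4}$. Thus
\[
\|m_k(t)\|_\infty\lesssim\bar M_{k+9}+N\int_0^t\tau^{-3/4}\|m_k(t-\tau)\|_\infty\dd\tau .
\]
Gronwall's lemma for weakly singular kernels concludes the proof.
\end{proof}

\subsection{Ellipticity}

\begin{proposition}[Ellipticity]\label{p:ell}
We have $A\gtrsim\sM$ in $[0,T]\times\T^3\times\R^3$.
\end{proposition}

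\begin{proof}
We apply \eqref{eq:renorm} with $\psi=e^{-\vv}$ and $\beta(f)=\log(1+\frac1{f+\delta})$, where $\delta>0$. These functions satisfy
\[
\beta\ge0,\qquad\beta'\le0,\qquad(\beta')^2\le\beta'',\qquad|\nabla\psi|+|\nabla^2\psi|\le C\psi .
\]
In particular $f\beta'-\beta\le0$. The two terms that are linear in $\nabla f$ are absorbed by the dissipation, since
\[
|\beta'v\cdot\nabla_xf|\le\kappa\beta''|\nabla_xf|^2+\frac{|v|^2}{4\kappa},\qquad2|\beta'A\nabla_vf\cdot\nabla\psi|\le\psi\beta''A\nabla_vf\cdot\nabla_vf+Ch\psi .
\]
Hence $L=\int\psi\beta(f)\dd v$ satisfies, uniformly in $\delta$,
\[
(\partial_t-\kappa\Delta_x)L\lesssim(1+h)(1+L).
\]
By \eqref{eq:lower}, $L(0)\lesssim1$. Since $[h]_2\lesssim1$, Duhamel's formula and Gronwall's lemma give $L\lesssim1$, as in the previous proof. Letting $\delta\to0$, we get
\[
\int_{B_1}\log(1+1/f)\dd v\lesssim1\quad\text{for all }(t,x).
\]
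By Chebyshev's inequality, $f(t,x,\cdot)\gtrsim1$ on at least half of $B_1$. Lemma~\ref{l:coef}(3) gives the result.
\end{proof}

\section{Global existence}\label{sec:global}

\subsection{The pointwise bound}\label{ss:point}

Set
\[
\Lambda=2+\sup_{[0,T]\times\T^3\times\R^3}f,\qquad P=1+[i]_\infty .
\]
We bound each of these quantities by a power of the other.

\begin{lemma}\label{l:moser}
We have $\Lambda\lesssim P^{12}$.
\end{lemma}

\begin{proof}
We use Moser's iteration in the form given by Alikakos \cite{alikakos}. Let $q\ge2$ and $u=\vv^{-3/2}f^{q/2}$. The constants below do not depend on $q$. Take $\psi=1$ and $\beta(f)=f^q$ in \eqref{eq:renorm}. With Proposition~\ref{p:ell}, we obtain
\[
\dt\iint f^q+c\iint|\nabla_{x,v}u|^2\le Cq\iint(1+\vv^3f)u^2 .
\]
By Sobolev's inequality, $\|f\|_{L^3_v}\lesssim i$. Proposition~\ref{p:hydro} then gives
\[
\|\vv^3f\|_{L^2_v}\le m_{12}^{1/4}\|f\|_{L^3_v}^{3/4}\lesssim P^{3/4}.
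\]
For each $(t,x)$, the Gagliardo--Nirenberg inequality therefore yields
\[
\int\vv^3fu^2\dd v\lesssim P^{3/4}\|u\|_{L^4_v}^2\lesssim P^{3/4}\|u\|_{L^2_v}^{1/2}\|\nabla_vu\|_{L^2_v}^{3/2}.
\]
By Young's inequality,
\[
\dt\iint f^q+\frac c2\iint|\nabla_{x,v}u|^2\le Cq^4P^3\iint u^2 .
\]
Nash's inequality on $\T^3\times\R^3$ reads $\iint u^2\le\eta\iint|\nabla_{x,v}u|^2+C\eta^{-3}(\iint u)^2$ for $0<\eta\le1$. Choosing for $\eta$ a small multiple of $q^{-4}P^{-3}$, we get
\[
\dt\iint f^q\le Cq^{16}P^{12}\Big(\iint f^{q/2}\Big)^2 .
\]
Let $b_l$ be the largest of $\sup_t\|f(t)\|_{L^{2^l}_{x,v}}$, $\|f(0)\|_{L^1_{x,v}}$ and $\|f(0)\|_{L^\infty_{x,v}}$. Then $b_l\le(C2^{16l}P^{12})^{2^{-l}}b_{l-1}$ for $l\ge1$. Since $b_0\lesssim1$, the result follows as $l\to\infty$.
\end{proof}

\begin{lemma}\label{l:P}
We have $P\lesssim\Lambda^{1/24}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a weighted bound.} We claim that, for every $k$,
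\begin{equation}\label{eq:ik}
\int_0^T\!\!\int i_k\dd x\dd t\lesssim\Lambda^2 .
\end{equation}
What matters is that the power of $\Lambda$ does not depend on $k$. Integrate \eqref{eq:renorm} in $(t,x)$, with $\beta(f)=f\log f$ and $\psi=\vv^{k+3}$. We have $|A|\lesssim h\lesssim\rho+\Lambda\lesssim\Lambda$ and
\[
2|\beta'A\nabla_vf\cdot\nabla\psi|\le\frac12\psi\frac{A\nabla_vf\cdot\nabla_vf}f+C\Lambda\psi f(1+|\log f|)^2 .
\]
Consequently
\[
\int_0^T\!\!\iint\psi\frac{A\nabla_vf\cdot\nabla_vf}f\lesssim\Lambda\sup_t\iint\psi f(1+|\log f|)^2\lesssim\Lambda\sup_t\iint\psi\big(\Lambda f+\sqrt f\big)\lesssim\Lambda^2,
\]
since all moments are bounded. Now \eqref{eq:ik} follows from Proposition~\ref{p:ell}.

\smallskip\noindent\textbf{Step 2: smoothing over a short time.} Let $0<\theta\le1$ and $0<t\le T$. Apply \eqref{eq:fisher-loc} with $t_0=\max(t-\theta,0)$. If $t_0=0$, the first term is at most $\|i(0)\|_\infty$. Otherwise it is at most $C\theta^{-3/2}$, by \eqref{eq:fisher-glob}. The term containing $\rho$ is bounded. In the flux term, \eqref{eq:split} gives $i_1\le\tau^{-1/4}i+\tau^ni_{4n+1}$ with $\tau=t-s\le\theta$. We take $n=74$ and use \eqref{eq:heat} and \eqref{eq:ik}. The result is
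\[
P\le C\big(\theta^{-3/2}+\theta^{1/4}P+\theta^{72}\Lambda^2\big).
\]
Choose $\theta=c\Lambda^{-1/36}$, with $c\le1$ so small that $Cc^{1/4}\le\frac12$.
\end{proof}

\begin{proposition}[Pointwise decay]\label{p:decay}
For every $k$, we have $f\lesssim\vv^{-k}$ in $[0,T_*)\times\T^3\times\R^3$. Moreover $\sM\lesssim A\lesssim\sM$ there.
\end{proposition}

\begin{proof}
The two lemmas give $\Lambda\lesssim\Lambda^{1/2}$. Hence $f$, $A$ and $E$ are bounded independently of $T$. In view of \eqref{eq:nondiv}, $Ke^{Kt}\vv^{-k}$ is, for large $K$, a supersolution of the linear equation satisfied by $f$. The maximum principle gives the decay. The bounds on $A$ follow from Proposition~\ref{p:ell} and Lemma~\ref{l:coef}(4).
\end{proof}

\subsection{The Schauder estimate}\label{ss:schauder}

\begin{proposition}[Second order estimate]\label{p:schauder}
We have $\|f(t)\|_{2,4}\lesssim1$ for $3T_*/4\le t<T_*$.
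\end{proposition}

\begin{proof}
We remove the anisotropy of $A$ by a change of variables, as in \cite{css}. Fix $(t_0,x_0,v_0)$ with $t_0\ge T_*/2$. Let $\sM_0=\sM(v_0)$, $r_0=\min(1,\sqrt{T_*}/2)$ and $0<r\le r_0\langle v_0\rangle^{-3/2}$. On $(-1,0]\times B_1\times B_1$, define
\[
\tilde f(s,y,w)=f\big(t_0+r^2s,\ x_0+ry,\ v_0+r\sM_0^{1/2}w\big).
\]
This function solves
\[
\partial_s\tilde f+rv\cdot\nabla_y\tilde f+r\sM_0^{-1/2}E\cdot\nabla_w\tilde f=\kappa\Delta_y\tilde f+\tilde A:\nabla_w^2\tilde f+8\pi r^2\tilde f^2,\qquad\tilde A=\sM_0^{-1/2}A\sM_0^{-1/2}.
\]
Here $|v-v_0|\le1$, so $\sM(v)$ is comparable to $\sM_0$. By Proposition~\ref{p:decay}, the equation is uniformly parabolic with bounded coefficients, independently of the base point. Moreover $\tilde f\lesssim\langle v_0\rangle^{-k}$ for every $k$.

First take $r=r_0\langle v_0\rangle^{-3/2}$. The Krylov--Safonov theorem \cite{ks} bounds the interior $C^\alpha$ norm of $\tilde f$ by $C\sup\tilde f$, for some fixed $\alpha\in(0,1)$. Returning to the original variables costs only a power of $\langle v_0\rangle$. Therefore, for every $k$,
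\[
|f(t,x,v)-f(t',x',v')|\lesssim\vv^{-k}\big(|t-t'|^{1/2}+|x-x'|+|v-v'|\big)^\alpha
\]
whenever $t,t'\ge T_*/2$ and $|v-v'|\le1$. It follows that $f$, $A$ and $E$ are bounded in the parabolic space $C^\alpha$ for $t\ge T_*/2$.

Now let $t_0\ge3T_*/4$ and take $r=r_0\langle v_0\rangle^{-3/\alpha}$. The $C^\alpha$ semi-norm of $\tilde A$ is at most $C\langle v_0\rangle^3r^\alpha\le C$, and the other coefficients are also bounded in $C^\alpha$. The interior parabolic Schauder estimate \cite[Chapter 8]{krylov} bounds the first and second derivatives of $\tilde f$ in $(y,w)$ at the origin by $C\sup\tilde f$. We return to the original variables and choose $k$ large.
\end{proof}

\subsection{Local well-posedness and positivity}

\begin{proposition}[Local well-posedness]\label{p:local}
Let $0\le f_{in}\in\cS$. There is $T_0>0$, depending only on $\kappa$, $\sigma$ and an upper bound for $\|f_{in}\|_{2,4}$, such that a smooth solution with datum $f_{in}$ exists on $[0,T_0]$. Two smooth solutions with the same datum coincide.
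\end{proposition}

\begin{proof}
Given $0\le g\in C([0,T_0];\cS)$, consider the linear problem
\begin{equation}\label{eq:lin}
(\partial_t+v\cdot\nabla_x+E[g]\cdot\nabla_v)f=\kappa\Delta_xf+A[g]:\nabla_v^2f+8\pi gf,\qquad f(0)=f_{in}.
\end{equation}
The $C^n$ norms of $A[g]$, $E[g]$ and $g$ are at most $C_n\|g\|_{n,4}$. If $A[g]$ is replaced with $A[g]+\delta\,\mathrm{Id}$, $0<\delta\le1$, the Feynman--Kac formula provides a non-negative solution with values in $\cS$. We claim that, for $n\ge2$ and uniformly in $\delta$,
\begin{equation}\label{eq:tame}
\|f(t)\|_{n,k}\le C_{n,k}\Big(\|f_{in}\|_{n,k}+\sum_{\substack{p,q\le n\\p+q\le n+2}}\int_0^t(1+\|g\|_{p,4})\|f\|_{q,k}\dd s\Big).
\end{equation}

We use Oleinik's version of Bernstein's method. The function $u=\vv^kf$ solves an equation with the same diffusion matrix, which we call $A$ in this proof. The additional lower order coefficients have $C^n$ norms at most $C(1+\|g\|_{n,4})$. Consider the equation for $W=\sum_{|\alpha|\le n}|\partial^\alpha u|^2$. It contains the dissipation
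\[
-2\sum_{|\alpha|\le n}A\nabla_v\partial^\alpha u\cdot\nabla_v\partial^\alpha u .
\]
The only commutator terms with $n+1$ derivatives of $u$ have the form $\partial^\alpha u\,(\partial A:S)$, where $S=\nabla_v^2\partial^{\alpha'}u$ and $|\alpha'|=n-1$. Since $A\ge0$, Oleinik's inequality \cite[Lemma 3.2.3]{sv} gives
\[
|\partial A:S|^2\le C\sup|\nabla^2_{x,v}A|\,\tr(SAS).
\]
These terms are therefore absorbed by the dissipation, up to $C\|g\|_{2,4}W$. The Leibniz rule and the maximum principle for $W$ give \eqref{eq:tame}. Letting $\delta\to0$, we obtain a solution of \eqref{eq:lin} that satisfies \eqref{eq:tame}.

Set $f_0=f_{in}$, and let $f_{l+1}$ solve \eqref{eq:lin} with $g=f_l$. By \eqref{eq:tame} with $(n,k)=(2,4)$, the norms $\|f_l\|_{2,4}$ are bounded on an interval $[0,T_0]$ as in the statement. For $n\ge3$, the right-hand side of \eqref{eq:tame} is linear in the norms of order $n$. Gronwall's lemma and an induction on $n$ thus bound every $\|f_l\|_{n,4}$, and then every $\|f_l\|_{n,k}$, on the same interval. Finally, the maximum principle gives
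\[
\|(f_{l+1}-f_l)(t)\|_{0,4}\le C\int_0^t\|f_l-f_{l-1}\|_{0,4}\dd s .
\]
The sequence converges to a smooth solution. The same estimate, applied to two solutions, gives uniqueness.
\end{proof}

The next lemma is purely qualitative. Its barrier is of the type used in \cite{hst19}.

\begin{lemma}[Positivity]\label{l:pos}
Let $f\not\equiv0$ be a smooth solution on $[0,T_*)$. For each $t_0\in(0,T_*)$, there are $c_0,C_0>0$ such that $f(t_0)\ge c_0e^{-C_0|v|^5}$.
\end{lemma}

\begin{proof}
The function $f$ is a supersolution for the operator
\[
\mathcal L=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v-\kappa\Delta_x-A:\nabla_v^2 .
\]
By the strong maximum principle for degenerate operators \cite{bony}, its zero set for $t>0$ is invariant along the directions of diffusion. If $f(t,x_0,v_0)=0$, then $f(t,\cdot,v_0)\equiv0$. Since $M_0>0$, there is $x_1$ with $\rho(t,x_1)>0$. For $(t',x)$ near $(t,x_1)$, the matrix $A(t',x,v)$ is positive definite for all $v$. Hence $f(t,x_1,\cdot)\equiv0$, a contradiction. Thus $f>0$ for $t>0$.

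Choose $t_1\in(0,t_0)$ with $t_0-t_1\le1$. There is $\eps>0$ such that $f\ge\eps$ on $[t_1,t_0]\times\T^3\times\overline B_1$. By Lemma~\ref{l:coef}(3), $A\ge c\vv^{-3}\mathrm{Id}$ for these times. Let $b=\eps e^{-\theta|v|^5}$ with $\theta=K/(t-t_1)\ge K$. For $|v|\ge1$,
\[
\frac{\mathcal Lb}b\le\frac{\theta^2}K|v|^5+C\theta|v|^4-c\theta^2|v|^5\le0
\]
if $K$ is large. The maximum principle in $\{|v|\ge1\}$ gives $f\ge b$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $f_{in}\not\equiv0$. Let $[0,T_*)$ be the maximal interval of existence given by Proposition~\ref{p:local}, and suppose that $T_*<\infty$. By Lemma~\ref{l:pos}, after a shift of the initial time, $f$ is positive and satisfies \eqref{eq:lower}. Proposition~\ref{p:schauder} shows that $\|f(t)\|_{2,4}$ stays bounded as $t\to T_*$. Applying Proposition~\ref{p:local} at a time close to $T_*$ extends the solution beyond $T_*$, a contradiction. \qed

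\section{Convergence to equilibrium}\label{sec:relax}

We now prove Theorem~\ref{thm:relax}. Here $\sigma=0$, we may assume that $f>0$, and all constants are independent of time. The total mass, momentum and energy are conserved, so $H$ is bounded below. By \eqref{eq:entropy}, the function
\[
\Sigma(t)=\kappa X(t)+\int\cD[f(t,x,\cdot)]\dd x
\]
is integrable on $(0,\infty)$. The main point is to show that no energy escapes to infinite velocity. We treat the regions $|v|\gtrsim t^{1/3}$ and $1\ll|v|\lesssim t^{1/3}$ separately.

\subsection{The energy of fast particles}

\begin{lemma}\label{l:fast}
As $t\to\infty$, we have $\iint_{|v|\ge2t^{1/3}}|v|^2f(t)\dd x\dd v\to0$.
\end{lemma}

\begin{proof}
For $R\ge1$, set $e_R=\int\min(|v|,R)^2f\dd v$ and $\rho_R=\int_{|v|\ge R}f\dd v$.

\smallskip\noindent\textbf{Step 1: a bound on $\int\rho_Re_R$.} Let $\mathbb S=\int v\otimes vf\dd v$, which is bounded in $L^1_x$. We have $(\partial_t-\kappa\Delta_x)j=-\nabla_x\cdot\mathbb S$. Using Duhamel's formula twice, we get for $t\ge1$
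\[
\rho(t)=G_1*(\rho-\nabla_x\cdot j)(t-1)+\sum_{p,q}\int_0^1\tau\,\partial_p\partial_qG_\tau*\mathbb S_{pq}(t-\tau)\dd\tau .
\]
Split the integral at $\tau=R^{-2}$ and use \eqref{eq:heat}. This gives $\rho\le CR+\rho'$, with $\rho'\ge0$ and $\|\rho'\|_{3/2}\le C/R$. Since
\[
e_R\le\min(m_2,R^2\rho)\le\min(m_2,CR^3)+R^2\rho',
\]
we obtain $\|e_R\|_{3/2}\le CR$.

Next, $\int\rho_R\le CR^{-2}$ and $\|\nabla\sqrt{\rho_R}\|_2^2\le X$. By the Poincar\'e--Sobolev inequality, $\rho_R\le CR^{-2}+\rho''$ with $\|\rho''\|_3\le CX$. Hence
\begin{equation}\label{eq:prod}
\int\rho_Re_R\dd x\le C(R^{-2}+RX).
\end{equation}

\smallskip\noindent\textbf{Step 2: the energy flux.} Let $\Theta$ be smooth and convex, with $\Theta=0$ on $[0,1]$ and $\Theta'=1$ on $[2,\infty)$. The function $\psi=R^2\Theta(|v|^2/R^2)$ satisfies
\[
\tfrac12|v|^2\un_{|v|\ge2R}\le\psi\le|v|^2\un_{|v|\ge R},\qquad\nabla\psi=2\theta v,\quad\theta=\Theta'(|v|^2/R^2).
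\]
Since $\Pi(z)v=\Pi(z)w$, we have
\[
|\Pi(z)(\nabla\psi-\nabla\psi_*)|\le2|\theta-\theta_*|\min(|v|,|w|).
\]
Moreover $|\theta-\theta_*|^2\le C|z|/R$, and $\theta=\theta_*$ unless $\max(|v|,|w|)\ge R$ and $\min(|v|,|w|)\le2R$. By \eqref{eq:weak1} and the Cauchy--Schwarz inequality,
\[
\Big|\int Q(f,f)\psi\dd v\Big|^2\le CR^{-1}\rho_Re_R\,\cD[f].
\]
With \eqref{eq:prod}, this gives $|\dt\iint f\psi|\le C\Sigma+CR^{-3/2}\Sigma^{1/2}$. Integrate over $[t_0,t]$, with $t_0\ge1$ and the fixed value $R=t^{1/3}$. We get
\[
\iint f(t)\psi\le\iint_{|v|\ge t^{1/3}}|v|^2f(t_0)+C\int_{t_0}^\infty\Sigma+C\Big(\int_{t_0}^\infty\Sigma\Big)^{1/2}.
\]
Let $t\to\infty$, and then $t_0\to\infty$.
\end{proof}

\subsection{The energy at intermediate velocities}

\begin{lemma}\label{l:mid}
Let $g>0$ be a Schwartz function on $\R^3$ with $\int g\ge c_1>0$ and $\int\vv^2g\le C_1$. For $1\le L\le R$,
\[
\int_{2L\le|v|\le2R}|v|^2g\dd v\le CL^{-2}+C\big(R^3\cD[g]\big)^{1/2},
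\]
where $C$ depends only on $c_1$ and $C_1$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and radial with $\un_{B_1}\le\chi\le\un_{B_2}$. Set $\chi_r=\chi(\cdot/r)$ and $\zeta=\chi_{2R}-\chi_L\ge0$. For $K\ge1$, consider the vector field
\[
\xi(v,w)=\zeta(v)\chi_K(w)|z|^2\Pi(z)v .
\]
It is orthogonal to $z$. Since $\Pi(z)v=\Pi(z)w$, it satisfies $|z||\xi|^2\le C_KR^3\vv^2$. Integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:xi}
\Big|\iint gg_*\,(\nabla_v-\nabla_w)\cdot\xi\Big|\le C_K\big(R^3\cD[g]\big)^{1/2}.
\end{equation}
We have the identities
\[
(\nabla_v-\nabla_w)\cdot(|z|^2\Pi(z)v)=-2(|v|^2-|w|^2),\qquad|z|^2\Pi(z)v\cdot v=|z|^2\Pi(z)v\cdot w=|v\wedge w|^2 .
\]
Because the cut-off functions are radial, they imply
\[
-(\nabla_v-\nabla_w)\cdot\xi\ge\zeta(v)|v|^2\big(2\chi_K(w)-C\un_{|w|\ge K}\big)-C|w|^2\un_{|v|\ge L}
\]
with an absolute constant $C$. Fix $K$ so large that $\int(2\chi_K-C\un_{|w|\ge K})g\dd w\ge c_1$. The result then follows from \eqref{eq:xi}.
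\end{proof}

\subsection{Proof of Theorem~\ref{thm:relax}}

We use the entropy dissipation estimate of Desvillettes \cite[Theorem 1]{desvillettes}. If the mass of $g$ is bounded above and below, and its energy and entropy are bounded above, then
\begin{equation}\label{eq:desv}
\int\vv^{-3}|\nabla\sqrt g|^2\dd v\le C(1+\cD[g]),
\end{equation}
where $C$ depends only on these bounds.

\smallskip\noindent\textbf{Step 1: choice of times and positions.} Since $\Sigma$ is integrable, there are times $t_n\to\infty$ with $t_n\Sigma(t_n)\to0$. Let $\bar f_n=\int f(t_n)\dd x$. The logarithmic Sobolev inequality on $\T^3$ gives
\begin{equation}\label{eq:lsi}
\iint\Big(\sqrt{f(t_n)}-\sqrt{\bar f_n}\Big)^2\le\iint f(t_n)\log\frac{f(t_n)}{\bar f_n}\le CX(t_n)=o(1/t_n).
\end{equation}
By Chebyshev's inequality, we can choose $x_n$ such that $g_n=f(t_n,x_n,\cdot)$ and $r_n=(\sqrt{g_n}-\sqrt{\bar f_n})^2$ satisfy
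\[
\cD[g_n]+\int r_n\dd v=o(1/t_n),\qquad\int g_n(\vv^2+|\log g_n|)\dd v\le C .
\]
In particular $g_n-\bar f_n\to0$ in $L^1$, and $\int g_n\to M_0$.

\smallskip\noindent\textbf{Step 2: identification of the limit.} By \eqref{eq:desv}, a subsequence of $g_n$ converges in $L^1$ to some $g$. Since $\cD[g_n]\to0$, the function $g(v)g(w)$ is invariant under rotations of $v-w$ with $v+w$ fixed. This property persists when $g$ is convolved with a Gaussian. Boltzmann's characterization of the equilibria then shows that $g$ is a Maxwellian.

Let $R_n=t_n^{1/3}$. Since $\bar f_n\le2g_n+2r_n$, Lemma~\ref{l:mid} gives, for each fixed $L\ge1$,
\[
\int_{2L\le|v|\le2R_n}|v|^2\bar f_n\dd v\le CL^{-2}+o(1).
\]
Together with Lemma~\ref{l:fast}, this shows that $\bar f_n\to g$ in $L^1(\vv^2\dd v)$. The conservation laws force $g=\mu$.

\smallskip\noindent\textbf{Step 3: convergence of the entropy.} By \eqref{eq:desv} and Sobolev's inequality, $\vv^{-3}g_n$ is bounded in $L^3$. Hence $g_n=(\vv^2g_n)^{3/5}(\vv^{-3}g_n)^{2/5}$ is bounded in $L^{15/11}$.

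On the set $\{\bar f_n\ge4g_n\}$ we have $\bar f_n\le4r_n$. By \eqref{eq:fisher-glob}, we also have $\|\bar f_n\|_{L^3}\le CI(t_n)\le Ct_n$. The $L^{15/11}$ norm of $\bar f_n$ on this set is therefore at most $Ct_n^{-3/5}t_n^{2/5}$. Thus $\bar f_n$ is bounded in $L^{15/11}(\R^3)$, and Step~2 implies $\int\bar f_n\log\bar f_n\to\int\mu\log\mu$.

By \eqref{eq:lsi}, $H(t_n)\to\int\mu\log\mu$. The relative entropy of $f(t)$ equals $H(t)-\int\mu\log\mu$ and is non-increasing, so it tends to zero as $t\to\infty$. The Csisz\'ar--Kullback inequality gives $f(t)\to\mu$ in $L^1$. Since $f(t)$ and $\mu$ have the same energy, the convergence also holds with the weight $\vv^2$. \qed

\end{document}
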